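\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\df}{\mathrm{def}}
\allowdisplaybreaks[1]

\begin{document}

\title{Cutoff for the random walk on unitriangular groups\\ over large fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
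\maketitle

\begin{abstract}
The basic random walk on the group of $n\times n$ unipotent upper-triangular matrices over $\FF_q$ adds a random multiple of a random column to the next column. Walks of this kind were among the first applications of supercharacter theory, but their mixing times have been known at best up to constant factors. This paper proves that the walk has a total variation cutoff at $2n^2$ steps whenever $q$ tends to infinity with $n$, however slowly. When $q/n^2\to\infty$, the transition has width $n^{4/3}$ and its profile is the Tracy--Widom GOE distribution. The main tool is an inequality, valid over every finite field, that bounds the probability that a random word is trivial by peeling rows and columns off the matrix.
\end{abstract}

\section{Introduction}

Let $N=\{1,2,\ldots,n\}$, and let $\UT_N$ be the group of unipotent upper-triangular matrices over the field $\FF_q$ with $q$ elements. It is generated by the elements
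$$x_i(a)=\Id+a\,e_{i,i+1},\qquad 1\leq i<n,\quad a\in\FF_q.$$
Start at the identity, and at each step multiply by $x_i(a)$, with $i$ and $a$ chosen uniformly. Let $\mu_m$ be the distribution after $m$ steps, and let
$$d_{n,q}(m)=\frac12\sum_{g\in\UT_N}\Big|\mu_m(g)-\frac{1}{|\UT_N|}\Big|$$
be its distance from the uniform distribution. The problem is to find when $d_{n,q}(m)$ becomes small, and whether it does so abruptly. An abrupt transition is called a \emph{cutoff}.

Such questions are usually attacked with irreducible characters, and those of $\UT_N$ are wild. This was one of the original motivations for studying supercharacters. Arias-Castro, Diaconis and Stanley \cite{ADS} used them to analyze a conjugation-invariant walk, and deduced bounds for the walk with generators $x_i(\pm1)$ by comparison; see \cite{Ne,NS} for later work on that version. For the walk above, Stong \cite{St} estimated the second eigenvalue, and Coppersmith and Pak \cite{CP} showed that $O(n^2)$ steps suffice when $q$ is at least of order $n^2$. Peres and Sly \cite{PS} proved that the mixing time has order $n^2$ for each fixed prime $q$. Ganguly and Martinelli \cite{GM} proved cutoff for a bounded number of columns when $q=2$. To our knowledge, neither cutoff nor the leading constant was known for the whole matrix, for any $q$ or any sequence of $q$.

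This paper determines both over large fields. Theorem \ref{Cutoff} states that for every $\epsilon>0$ there is a $q_0$, \emph{independent of $n$}, such that
\begin{equation}\label{IntroCutoff}
d_{n,q}\big((2-\epsilon)n^2\big)\longrightarrow 1\qquad\text{and}\qquad d_{n,q}\big((2+\epsilon)n^2\big)\longrightarrow 0
\end{equation}
as $n\to\infty$, uniformly in $q\geq q_0$. In particular, there is a cutoff at $2n^2$ along every sequence $q=q(n)\to\infty$. If $q/n^2\to\infty$, then Theorem \ref{Profile} gives the shape of the transition,
$$d_{n,q}\big(2n^2+2^{1/3}z\,n^{4/3}\big)\longrightarrow 1-F_1(z),$$
where $F_1$ is the Tracy--Widom GOE distribution function. For a fixed large $q$, (\ref{IntroCutoff}) confines the transition to a short interval around $2n^2$. We do not prove cutoff for fixed $q$.

The constant $2$ comes from the Bruhat decomposition. The Bruhat cell of the walk is a permutation that follows a random sorting process, except that each step may go wrong with probability $1/q$. When $q/n^2\to\infty$ no step goes wrong, and the result follows quickly from the work of Bufetov, Gorin and Romik \cite{BGR}. The difficulty lies in smaller fields. For fixed $q$ a positive proportion of the steps go wrong, and the Bruhat cell bounds the density of $\mu_m$ only up to a factor $e^{O(n^2)}$.

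To remove this factor, we start from the observation of Peres and Sly that the last column is a linear function of the coefficients of the steps $x_{n-1}$. We apply it to a pair of walks with the same endpoint, and at both sides of the matrix. Each row or column that is removed leaves a penalty, and Theorem \ref{Peeling} shows that the penalties can be combined so that almost nothing is lost. The idea of working inward in layers was suggested by Bragg and Thiem's approach to restricting supercharacters \cite{BT}, and the penalties are counts of basis vectors in their rainbow modules. The proofs do not otherwise use character theory.

The paper is organized as follows. Section \ref{SectionPreliminaries} sets up the walk and compares its Bruhat cell with biased card shuffling. Section \ref{SectionLarge} proves the lower bound and treats very large fields. Section \ref{SectionPeeling} proves the peeling inequality, and Section \ref{SectionCutoff} uses it to prove cutoff.

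\vspace{.4cm}

\noindent\textbf{Some remarks on notation.} Rows and columns are indexed by intervals of $\ZZ$, since we pass to both smaller and larger matrices. All limits are as $n\to\infty$, and a non-integer number of steps is rounded down. An event holds \emph{with high probability} if its probability tends to $1$ uniformly over the values of $q$ under consideration.

\section{Preliminaries}\label{SectionPreliminaries}

This section introduces words and rank functions, and states the results on exclusion processes that we use.

\subsection{Words and walks}

Let $K\subseteq\ZZ$ be a finite interval. For an interval $J\subseteq K$, write $b_J$ for the restriction of a row vector $b\in\FF_q^K$, and $X_J$ for the $J\times J$ submatrix of a matrix $X$. The map $X\mapsto X_J$ is a homomorphism $\UT_K\to\UT_J$.

A \emph{site} of $K$ is an integer $i$ with $i,i+1\in K$. A \emph{word} is a sequence of sites $(i_1,\ldots,i_L)$. Given \emph{coefficients} $a_1,\ldots,a_L\in\FF_q$, let
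$$X^{(m)}=x_{i_1}(a_1)\cdots x_{i_m}(a_m),$$
and call $X=X^{(L)}$ the \emph{product}. In probabilistic statements the coefficients are always independent and uniform.

In the \emph{continuous-time walk} on $\UT_K$, each site has an independent Poisson clock of rate $1$, and $X(t)$ is the product for the word listing the rings up to time $t$. Note that
\begin{itemize}
\item $X(t)_J$ is the continuous-time walk on $\UT_J$,
\item $X(t)^{-1}$ has the same distribution as $X(t)$,
\item if $N\subseteq K$ and the sites of $N$ are conditioned to ring $m$ times in all, then $X(t)_N$ has distribution $\mu_m$.
\end{itemize}
As for any Markov chain, $d_{n,q}(m)$ is nonincreasing in $m$.

\subsection{Bruhat cells}

Let $B^-\subseteq\GL_K(\FF_q)$ be the subgroup of lower-triangular matrices. Each $X\in\GL_K(\FF_q)$ lies in $B^-\sigma(X)B^-$ for a unique permutation matrix $\sigma(X)$. Let $\ell(X)$ be the number of inversions of $\sigma(X)$. The double coset of $X$ consists of $q^{\ell(X)}$ cosets $B^-Y$, and it is determined by the \emph{rank function}
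$$\rho_X(x,y)=\rank\,(X_{ij})_{i\leq x,\ j>y}.$$
The Bruhat order is given by $\sigma\leq\tau$ if and only if $\rho_\sigma\leq\rho_\tau$. If $E_x\subseteq\FF_q^K$ is the space of row vectors supported on the indices $\leq x$, then
\begin{equation}\label{RankAsDimension}
\dim(E_xX\cap E_y)=\dim E_x-\rho_X(x,y).
\end{equation}
Let $s_i$ be the transposition of $i$ and $i+1$. Write $\sigma^{+i}$ for the longer of $\sigma,\sigma s_i$, and $\sigma^{-i}$ for the shorter. Both operations preserve the Bruhat order.

\begin{lemma}\label{OneStep}
Let $X\in\UT_K$ and $\sigma=\sigma(X)$. Then $\sigma(Xx_i(a))\in\{\sigma^{+i},\sigma^{-i}\}$ for all $a\in\FF_q$, and $\sigma^{-i}$ occurs for at most one $a$.
\end{lemma}

\begin{proof}
For $a\neq0$ we have $x_i(a)\in B^-s_iB^-$, which gives the first claim. If $Y\in B^-\sigma^{-i}B^-$ and $a\neq 0$, then $Yx_i(a)\in B^-\sigma^{-i}B^-s_iB^-=B^-\sigma^{+i}B^-$, which gives the second.
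\end{proof}

\begin{lemma}\label{Density}
For $g\in\UT_K$ and $t\geq0$,
$$\PP(X(t)=g)\leq e^{|K|t}q^{-\ell(g)}.$$
\end{lemma}

\begin{proof}
Let $\phi(g)=q^{-\ell(g)}$. On a coset $\{gx_i(a)\mid a\in\FF_q\}$, the length takes values in a set $\{l,l+1\}$, and equals $l$ at most once. The average of $\phi$ on the coset is therefore at most $2q^{-l-1}\leq2\phi(g)$. The initial distribution is bounded by $\phi$, so for a word of length $L$ the distribution of the product is bounded by $2^L\phi$. Finally, $\EE(2^L)=e^{(|K|-1)t}$.
\end{proof}

\subsection{Biased shuffles}

Fix $1/2<p\leq1$ and let $v=2p-1$. The \emph{biased shuffle} $\sigma_p(t)$ starts at the identity. When site $i$ rings, it replaces $\sigma$ by $\sigma^{+i}$ with probability $p$, and by $\sigma^{-i}$ otherwise. The case $p=1$ is the oriented swap process of \cite{AHR}. For the relationship between biased shuffles and Hecke algebras, see \cite{DR}.

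For fixed $x$, place a particle in each column of $\sigma_p(t)$ whose nonzero entry lies in a row $\leq x$. These particles perform the exclusion process with jumps to the right at rate $p$ and to the left at rate $1-p$. The number of particles to the right of $y$ is $\rho_{\sigma_p(t)}(x,y)$. We use the following published results.

\begin{proposition}\label{Quoted}\hfill
\begin{enumerate}
\item[(a)] \textup{\cite{Ro,Re}} Start this exclusion process on $\ZZ$ with particles at the integers $\leq0$. For $|z|\leq v$, the number of particles to the right of $zt$ at time $t$, divided by $t$, converges in probability to $(v-z)^2/4v$ as $t\to\infty$.
\item[(b)] \textup{\cite{LL}} For $p<1$ and $c>2/v$, the total variation distance between the biased shuffle on $N$ at time $cn$ and its stationary distribution tends to $0$.
\item[(c)] \textup{\cite{BGR}} If $T_n$ is the time at which $\sigma_1$ reaches the longest permutation $w_0$ of $N$, then $(T_n-2n)/(2n)^{1/3}$ converges in distribution to $F_1$.
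\end{enumerate}
\end{proposition}

\begin{corollary}\label{Typical}
Let $K=[-10n,11n]$, fix $0<c\leq3$ and $\zeta>0$, and let $u=cn$. There is a $q_0$ such that for $q\geq q_0$ the following hold with high probability.
\begin{enumerate}
\item[(a)] For all $0\leq x,y\leq n$ with $|x-y|\leq u/2$,
$$\Big|\rho_{X(u)}(x,y)-\frac{(u+x-y)^2}{4u}\Big|\leq\zeta n.$$
\item[(b)] If $c>2$, then $\ell(X(u)_N)\geq\binom n2-\zeta n^2$.
\end{enumerate}
The upper bound on $\rho_{X(u)}$ in \textup{(a)} needs no restriction on $q$.
\end{corollary}

\begin{proof}
Suppose $1/q\leq1-p$. By Lemma \ref{OneStep}, at each ring the walk moves to the shorter permutation with conditional probability $r\leq1-p$. Declare the ring ``tails'' if this happens, and otherwise declare it tails with probability $(1-p-r)/(1-r)$. The resulting coins are independent, and each is tails with probability $1-p$. Let $\sigma_p$ take the shorter permutation exactly on tails. Since $\sigma\mapsto\sigma^{\pm i}$ preserves order,
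\begin{equation}\label{Sandwich}
\sigma_p(t)\leq\sigma(X(t))\leq\sigma_1(t).
\end{equation}
The second inequality holds for every $q$.

(a) Run the exclusion processes on $K$ and on $\ZZ$ with the same clocks and coins. A discrepancy starts at an end of $K$ and advances at most one site at rate $1$, so with high probability it does not reach $[0,n]$ by time $3n$. Thus Proposition \ref{Quoted} (a) applies to both sides of (\ref{Sandwich}). Choose $p$ close to $1$, and apply it on a fixed fine grid of values $(x/n,y/n)$. This suffices, since rank functions are $1$-Lipschitz in each variable.

(b) Use (\ref{Sandwich}) on $N$, with $p<1$ chosen so that $c>2/v$. The stationary distribution of the shuffle is proportional to $(p/(1-p))^{\ell(\sigma)}$. It gives the permutations of length less than $\binom n2-\zeta n^2$ total mass at most $n!\,((1-p)/p)^{\zeta n^2}=o(1)$. Now apply Proposition \ref{Quoted} (b).
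\end{proof}

\section{The lower bound and very large fields}\label{SectionLarge}

This section collects what can be read directly from the Bruhat cell. Before $2n^2$ steps, the upper right quarter of the matrix has too small a rank.

\begin{proposition}\label{Lower}
For $0<\epsilon<1$, we have $d_{n,q}((2-2\epsilon)n^2)\to1$ uniformly in $q$.
\end{proposition}

\begin{proof}
Let $t=(2-\epsilon)n$ and $k=\lfloor n/2\rfloor$. By Corollary \ref{Typical}, with high probability the upper right $k\times(n-k)$ block of $X(t)_N$ has rank at most $k-\epsilon n/8$. For a uniform element of $\UT_N$, the left kernel of this block has expected size at most $2$, so the same event has probability at most $2q^{-\epsilon n/8}$. Thus the distance of $X(t)_N$ from uniform tends to $1$. With high probability the sites of $N$ ring more than $(2-2\epsilon)n^2$ times by time $t$, and the result follows by monotonicity.
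\end{proof}

\begin{theorem}\label{Profile}
Let $L_n$ be the number of rings that $\sigma_1$ needs to reach the longest permutation of $N$. For all $n$, $q$ and $m$,
$$\big|d_{n,q}(m)-\PP(L_n>m)\big|\leq\frac{\max\{m,n^2\}}{q}.$$
Consequently, if $q/n^2\to\infty$, then for every real $z$,
$$d_{n,q}\big(2n^2+2^{1/3}z\,n^{4/3}\big)\longrightarrow1-F_1(z).$$
\end{theorem}

\begin{proof}
Fix a word of length $m$, and let $\tau$ be the permutation reached by $\sigma_1$. Let $\nu(g)$ be the probability that the product is $g$ and that every step moves to the longer permutation. By Lemma \ref{OneStep}, $\nu$ has total mass at least $1-m/q$.

We claim that $\nu\leq q^{-\ell(\tau)}$, and induct on $m$. A step at site $i$ averages over the cosets $\{gx_i(a)\mid a\in\FF_q\}$ and discards some mass, so it cannot increase the maximum of $\nu$. If it lengthens $\tau$, then each coset contained at most one point of the support, and the maximum is divided by at least $q$. This proves the claim. (For reduced words, this is the injectivity of the parametrizations in \cite{BFZ}.)

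If $\tau=w_0$, then $\nu\leq1/|\UT_N|$, so the product is within $m/q$ of uniform. This gives the upper bound. Applied to a reduced word for $w_0$, the claim also shows that $\{g\mid\sigma(g)=w_0\}$ has uniform measure at least $1-n^2/q$. By (\ref{Sandwich}) its $\mu_m$-measure is at most $\PP(L_n\leq m)$, which gives the lower bound.

Given $L_n$, the variable $(n-1)T_n$ is a sum of $L_n$ independent exponentials of mean $1$. Hence $L_n-(n-1)T_n$ is of order $n$ in probability, and Proposition \ref{Quoted} (c) gives the last statement.
\end{proof}

\section{Peeling rows and columns}\label{SectionPeeling}

This section bounds the probability that a fixed word has trivial product, and then the probability that two fixed words have the same product. Its results hold for every $q$.

\subsection{Entrances and exits}

Fix a word $(i_1,\ldots,i_L)$ for $K$, and an interval $J=[c,d]$ with $c-1,d+1\in K$. Call $m$ an \emph{entrance} of $J$ if $i_m=c-1$, and an \emph{exit} of $J$ if $i_m=d$. Define three matrices.
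\begin{itemize}
\item $R_J$ has one row for each entrance $m$, namely row $c$ of $(X_J^{(m)})^{-1}$.
\item $C_J$ has one column for each exit $m'$, namely column $d$ of $X_J^{(m')}$.
\item $T_J$ has $(m,m')$ entry $(R_JC_J)_{mm'}$ if $m<m'$, and $0$ otherwise.
\end{itemize}
They depend only on the word and on the coefficients at the sites of $J$. Let
$$\kappa(J)=|J|-\rank\,C_J\qquad\text{and}\qquad\kappa^\dag(J)=|J|-\rank\,R_J.$$
Let $\gamma(J)$ be the rank of the bilinear form $(a,a')\mapsto aT_Ja'$, restricted to the row vectors $a$ with $aR_J=0$ and the column vectors $a'$ with $C_Ja'=0$. Counting the left kernel of the following block matrix gives
\begin{equation}\label{Bordered}
\rank\begin{bmatrix}T_J&R_J\\ C_J&0\end{bmatrix}=\gamma(J)+\rank\,R_J+\rank\,C_J.
\end{equation}

Write $K=K_<\sqcup J\sqcup K_>$ with $K_<<J<K_>$, and divide the product $X$ into blocks accordingly.

\begin{lemma}\label{Blocks}
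There are matrices $P$ and $Q$ such that
$$X_{<J}=PR_JX_J,\qquad X_{J>}=C_JQ,\qquad X_{<>}=PT_JQ.$$
Row $c-1$ of $P$ is the vector of entrance coefficients, and column $d+1$ of $Q$ is the vector of exit coefficients.
\end{lemma}

\begin{proof}
For $i<j$, the entry $X_{ij}$ is the sum, over the subwords $(i,i+1,\ldots,j-1)$, of the products of their coefficients. A subword contributing to one of these three blocks uses exactly one entrance, exactly one exit, or one of each, respectively. Split it at those letters. This gives the formulas, where column $m$ of $P$ is $a_m$ times column $c-1$ of $X^{(m)}_{K_<}$, and row $m'$ of $Q$ is $a_{m'}$ times row $d+1$ of $((X^{(m')})^{-1}X)_{K_>}$.
\end{proof}

The next lemma describes the effect of adding one row or one column.

\begin{lemma}\label{OneLayer}
Fix the coefficients at the sites of $J$, and suppose $X_J=\Id$. For $\beta\geq0$, averaging over the other coefficients gives
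\begin{align*}
q^{|J|}\,\EE\Big(\mathbf 1_{X_{J'}=\Id}\ q^{\beta\kappa(J')}\Big)&\leq\big(1+q^{\beta-\gamma(J)}\big)\,q^{\kappa^\dag(J)+\beta\kappa(J)} &&\text{for }J'=[c-1,d],\\
q^{|J|}\,\EE\Big(\mathbf 1_{X_{J'}=\Id}\ q^{\beta\kappa^\dag(J')}\Big)&\leq\big(1+q^{\beta-\gamma(J)}\big)\,q^{\kappa(J)+\beta\kappa^\dag(J)} &&\text{for }J'=[c,d+1].
\end{align*}
\end{lemma}

\begin{proof}
Let $J'=[c-1,d]$, and let $a$ be the row vector of entrance coefficients of $J$. By Lemma \ref{Blocks}, $X_{J'}=\Id$ if and only if $aR_J=0$. This has probability $q^{\kappa^\dag(J)-|J|}$. Applying the same lemma to the initial segments of the word gives
$$C_{J'}=\begin{bmatrix}aT_J\\ C_J\end{bmatrix}.$$
Thus $\kappa(J')=\kappa(J)+1$ if $aT_J$ lies in the row space of $C_J$, and $\kappa(J')=\kappa(J)$ otherwise. The first case occurs exactly when $aT_J$ annihilates the kernel of $C_J$. Given $aR_J=0$, this has probability $q^{-\gamma(J)}$, and the first inequality follows.

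Let $J'=[c,d+1]$, and let $a'$ be the column vector of exit coefficients of $J$. Now $X_{J'}=\Id$ if and only if $C_Ja'=0$. By block inversion, the new column of $R_{J'}$ has $m$th entry $-\sum_{m'<m}(R_JC_J)_{mm'}a'_{m'}$. It therefore equals $(T_J-R_JC_J)a'$, which is $T_Ja'$ when $C_Ja'=0$. The rest of the argument is the same.
\end{proof}

\subsection{The peeling inequality}

From now on, assume $n\geq3$ and $[0,n+1]\subseteq K$.

\begin{theorem}\label{Peeling}
Fix a word and a number $\Delta\geq0$. Let $\cH$ be the event that
\begin{equation}\label{GammaCondition}
\gamma(J)\geq n-|J|+\Delta
\end{equation}
for every nonempty interval $J\subseteq[2,n-1]$. Then
$$\PP\big(X_N=\Id\text{ and }\cH\big)\leq\frac{(1+q^{-\Delta})^n}{|\UT_N|}.$$
\end{theorem}

\begin{proof}
For an interval $I\subseteq N$, let $\cH_I$ be the event that $X_I=\Id$ and that (\ref{GammaCondition}) holds for all nonempty intervals $J\subseteq I\cap[2,n-1]$. It depends only on the coefficients at the sites of $I$. Define
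$$Z(I)=q^{\binom{|I|}2}\,\EE\Big(\mathbf 1_{\cH_I}\,q^{(n-|I|)\kappa(I)}\Big),\qquad Z^\dag(I)=q^{\binom{|I|}2}\,\EE\Big(\mathbf 1_{\cH_I}\,q^{(n-|I|)\kappa^\dag(I)}\Big).$$
Averaging over the coefficients at site $n-1$ gives
$$|\UT_N|\ \PP\big(X_N=\Id\text{ and }\cH\big)=Z([1,n-1]).$$

Let $J=[c,d]\subseteq[2,n-1]$ and $\beta=n-|J|-1$. On $\cH_J$ we have $\beta-\gamma(J)\leq-\Delta$. By the weighted arithmetic--geometric mean inequality,
$$q^{\kappa^\dag(J)+\beta\kappa(J)}\leq\frac1{\beta+1}\,q^{(\beta+1)\kappa^\dag(J)}+\frac\beta{\beta+1}\,q^{(\beta+1)\kappa(J)}.$$
Since $\beta+1=n-|J|$ and $\cH_{[c-1,d]}\subseteq\cH_J$, Lemma \ref{OneLayer} implies
$$Z([c-1,d])\leq(1+q^{-\Delta})\max\{Z(J),Z^\dag(J)\}.$$
By the second half of that lemma, the same bound holds for $Z^\dag([c,d+1])$.

Starting from $Z([1,n-1])$, apply these bounds until the interval is a single point $J\subseteq[2,n-1]$. On $\cH_J$ we have $\gamma(J)>0$, so $J$ has an entrance and an exit, and $\kappa(J)=\kappa^\dag(J)=0$. Thus $Z(J),Z^\dag(J)\leq1$, as desired.
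\end{proof}

\begin{example}
Let $n=3$ and $J=\{2\}$, and suppose both sites occur in the word. Then $X_N=\Id$ says that the entries of $a$ sum to zero, the entries of $a'$ sum to zero, and $aT_Ja'=0$. Hence
$$|\UT_N|\ \PP(X_N=\Id)=1+(q-1)q^{-\gamma(J)}.$$
\end{example}

\begin{remark}
The restriction to $\UT_J$ of the rainbow supercharacter with $\beta$ arcs \cite{BT} is a multiple of the permutation character on $\beta$-tuples of vectors in $\FF_q^J$. The weight $q^{\beta\kappa(J)}$ counts the tuples whose last coordinates, as the word acts, vanish at every exit. In this sense each row or column that is peeled away adds one arc to a rainbow.
\end{remark}

\subsection{Two words with the same product}

Let $X$ and $X'$ be the products of two words. The \emph{doubled word} is the first word followed by the reverse of the second, with the coefficients of the second negated. Its product is $X(X')^{-1}$, so Theorem \ref{Peeling} applies to the event $X_N=X'_N$. We now bound $\gamma$ for the doubled word in terms of $X$ and $X'$ alone.

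For $J=[c,d]$, let
$$W_d(X)=\{b\in E_d\mid bX\in E_d\},\qquad\Lambda_J(X)=\big\{(b_J,(bX)_J)\mid b\in W_d(X)\big\}\subseteq\FF_q^J\times\FF_q^J,$$
and define the \emph{defect}
$$\df(J)=2|J|-\dim\big(\Lambda_J(X)+\Lambda_J(X')\big).$$

\begin{proposition}\label{Defect}\hfill
\begin{enumerate}
\item[(a)] If $X_J=X'_J$, then the doubled word satisfies
$$\gamma(J)\geq\rho_X(d,d)+\rho_{X'}(d,d)-|J|-\df(J).$$
\item[(b)] If $J_1=[c,e]$ and $J_2=[e+1,d]$, then $\df(J)\leq\df(J_1)+\df(J_2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $R,C,T$ and $R',C',T'$ be the matrices of the two words for $J$. Since $X_J=X'_J$, the second half of the doubled word visits the same elements of $\UT_J$ as the second word, in reverse order. Up to the order of rows and columns, the block matrix (\ref{Bordered}) of the doubled word is therefore the first of
$$\begin{bmatrix}T&RC'&R\\0&R'C'-T'&R'\\C&C'&0\end{bmatrix},\qquad
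\begin{bmatrix}T&0&R\\0&-T'&R'\\C&C'&0\end{bmatrix},\qquad
\begin{bmatrix}X_{<>}&0&X_{<J}\\0&-X'_{<>}&X'_{<J}\\X_{J>}&X'_{J>}&0\end{bmatrix}.$$
A column operation turns the first into the second. By Lemma \ref{Blocks}, multiplying the second by $\mathrm{diag}(P,P',\Id)$ on the left and $\mathrm{diag}(Q,Q',X_J)$ on the right gives the third.

A row vector $(u,u',z)$ is in the left kernel of the third matrix if and only if $b=(u,z,0)$ lies in $W_d(X)$, $b'=(-u',z,0)$ lies in $W_d(X')$, and $(bX)_J=(b'X')_J$. So this kernel consists of the pairs in $W_d(X)\times W_d(X')$ with the same image in $\FF_q^J\times\FF_q^J$. By (\ref{RankAsDimension}), its dimension is
$$\dim W_d(X)+\dim W_d(X')-\big(2|J|-\df(J)\big)=2|K_<|-\rho_X(d,d)-\rho_{X'}(d,d)+\df(J).$$
The matrix has $2|K_<|+|J|$ rows, so its rank is $\rho_X(d,d)+\rho_{X'}(d,d)+|J|-\df(J)$. By (\ref{Bordered}), this rank is at most $\gamma(J)+2|J|$.

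(b) Restriction to $J_2$ maps $\Lambda_J(X)+\Lambda_J(X')$ onto $\Lambda_{J_2}(X)+\Lambda_{J_2}(X')$. Since $W_e\subseteq W_d$, its kernel contains a copy of $\Lambda_{J_1}(X)+\Lambda_{J_1}(X')$.
\end{proof}

\section{Cutoff}\label{SectionCutoff}

This section proves the main theorem.

\begin{theorem}\label{Cutoff}
For every $0<\epsilon<1$ there is a $q_0$ such that
$$\lim_{n\to\infty}\ \inf_{q}\ d_{n,q}\big((2-\epsilon)n^2\big)=1\qquad\text{and}\qquad\lim_{n\to\infty}\ \sup_{q\geq q_0}\ d_{n,q}\big((2+\epsilon)n^2\big)=0.$$
In particular, for every sequence of prime powers $q(n)\to\infty$, the walk has a cutoff at $2n^2$.
\end{theorem}

The first limit is Proposition \ref{Lower}. For the second, the plan is as follows. Run two independent walks for a time $t$ slightly greater than $2n$. By Corollary \ref{Typical}, each rank in Proposition \ref{Defect} (a) is about $t/4$, so (\ref{GammaCondition}) holds as soon as the defects are small. By Proposition \ref{Defect} (b), it is enough to bound the defects of narrow intervals. These are controlled by short stretches at the beginning and end of the walks, and are large only with probability $q^{-cn^2}$. For such unlikely events, the crude bound of Lemma \ref{Density} is sufficient.

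\subsection{Regular matrices}

Fix $0<\epsilon<1$, let $K=[-10n,11n]$, and set
\begin{equation}\label{Parameters}
t=(2+\epsilon)n,\qquad s=\frac{\epsilon n}4,\qquad\eta=\frac{\epsilon^2}{1000},\qquad w=\lfloor\eta n\rfloor,\qquad\theta=\Big\lceil\frac{2\eta^2n}{\epsilon}\Big\rceil.
\end{equation}
A \emph{strip} is an interval $S=[x-w+1,x]\subseteq N$ with $x$ a multiple of $w$. Call $Y\in\GL_K(\FF_q)$ \emph{$u$-regular} if
$$\Big|\rho_Y(x,y)-\frac u4-\frac{x-y}2\Big|\leq\theta\qquad\text{for all $0\leq x,y\leq n$ with $|x-y|\leq w$}.$$

Write $X=X(t)=AMB$, where $A$, $M$ and $B$ are the independent products over the time intervals $[0,s]$, $(s,t-s]$ and $(t-s,t]$. Let $\cG$ be the event that
\begin{enumerate}
\item[(G1)] $B$ and $A^{-1}$ are $s$-regular,
\item[(G2)] $AM$ and $(MB)^{-1}$ are $(t-s)$-regular,
\item[(G3)] $X$ and $X^{-1}$ are $t$-regular,
\item[(G4)] $\ell(M_N)\geq\binom n2-\theta^2$.
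\end{enumerate}
For $u\geq s$ and $|x-y|\leq w$ we have $(x-y)^2/4u\leq\theta/2$, and $t-2s=(2+\epsilon/2)n$. By Corollary \ref{Typical}, $\cG$ holds with high probability for $q\geq q_0(\epsilon)$.

For a strip $S=[x-w+1,x]$ and $Y\in\GL_K(\FF_q)$, let
$$F_S(Y)=\{b_S\mid b\in E_xY\cap E_x\}\subseteq\FF_q^S.$$
Let $X'=A'M'B'$ be an independent copy of the walk, with corresponding event $\cG'$. Let $\cB$ be the event that for some strip $S$,
$$\dim\big(F_S(B)\cap F_S(B')\big)\geq10\theta\qquad\text{or}\qquad\dim\big(F_S(A^{-1})\cap F_S((A')^{-1})\big)\geq10\theta.$$

\begin{lemma}\label{GoodPairs}
Let $n$ be large. If $X_N=X'_N$, the events $\cG$ and $\cG'$ hold, and $\cB$ does not, then the doubled word satisfies \textup{(\ref{GammaCondition})} with $\Delta=\epsilon n/4$ for every nonempty interval $J\subseteq N$.
\end{lemma}

\begin{proof}
Fix a strip $S=[x-w+1,x]$, and let
$$D_S(X)=\{(bX)_S\mid b\in W_x(X)\cap E_{x-w}\}.$$
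By definition, $\Lambda_S(X)$ contains both $0\times D_S(X)$ and $D_S(X^{-1})\times0$. By (\ref{RankAsDimension}) and (G3),
$$\dim D_S(X)=\rho_X(x-w,x-w)-\rho_X(x-w,x)\geq\frac w2-2\theta.$$

Next we compare $D_S(X)$ with $F_S(B)$. The space $W^*=\{b\in E_x\mid bAM\in E_x,\ bAMB\in E_x\}$ has codimension at most $\rho_{AM}(x,x)+\rho_B(x,x)$ in $E_x$. By (G1)--(G3), its codimension in $W_x(X)$ is at most
$$\rho_{AM}(x,x)+\rho_B(x,x)-\rho_X(x,x)\leq3\theta.$$
If $b\in W^*$, then $(bX)_S\in F_S(B)$. Thus
$$\dim\big(D_S(X)\cap F_S(B)\big)\geq\frac w2-5\theta.$$
The same holds for $X'$. Since $\cB$ fails, the two subspaces so obtained meet in dimension less than $10\theta$, and so
$$\dim\big(D_S(X)+D_S(X')\big)\geq w-20\theta.$$
The same argument applies to $X^{-1}=(MB)^{-1}A^{-1}$ and $(X')^{-1}$. We conclude that $\df(S)\leq40\theta$.

An interval $J\subseteq N$ is a disjoint union of at most $n/w$ strips and at most two intervals of size less than $w$. By Proposition \ref{Defect} (b) and (\ref{Parameters}),
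$$\df(J)\leq4w+\frac{40\theta n}w=\Big(4\eta+\frac{80\eta}\epsilon+o(1)\Big)n\leq\frac{\epsilon n}{10}.$$
By Proposition \ref{Defect} (a) and (G3),
$$\gamma(J)\geq\frac t2-2\theta-|J|-\frac{\epsilon n}{10}\geq n-|J|+\frac{\epsilon n}4,$$
as desired.
\end{proof}

\subsection{Transversality}

It remains to show that $\cB$ is very unlikely. Call a subspace $F\subseteq\FF_q^w$ \emph{balanced} if, for every $j$, the vectors of $F$ supported on the first $j$ coordinates form a space of dimension at most $j/2+2\theta$. For $F=F_S(Y)$, this dimension is $\rho_Y(x,x-w)-\rho_Y(x,x-w+j)$ by (\ref{RankAsDimension}). Thus $F_S(Y)$ is balanced whenever $Y$ is $s$-regular.

\begin{lemma}\label{Transversal}
Let $F,F'\subseteq\FF_q^w$ be balanced, and let $g$ be a uniformly random invertible lower-triangular $w\times w$ matrix. Then
$$\PP\big(\dim(Fg\cap F')\geq10\theta\big)\leq2^wq^{-10\theta^2}.$$
\end{lemma}

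\begin{proof}
Let $r=10\theta$, and fix $j_1<\cdots<j_r$. Call a sequence of vectors $(b_1,\ldots,b_r)$ a \emph{frame} if the last nonzero coordinate of $b_k$ is in position $j_k$ for each $k$. Put $\alpha=(1-1/q)^r$. There are $\alpha q^{\sum j_k}$ frames, and the lower-triangular group permutes them transitively. Each of $F$ and $F'$ contains at most $\alpha q^{\sum(j_k/2+2\theta)}$ of them. The expected number of frames in $Fg\cap F'$ is therefore at most $\alpha q^{4\theta r}$.

A subspace that contains one frame contains at least $\alpha q^{1+2+\cdots+r}$ of them. Hence $Fg\cap F'$ contains a frame with probability at most $q^{4\theta r-r^2/2}=q^{-10\theta^2}$. Every subspace of dimension at least $r$ contains a frame for one of the at most $2^w$ choices of $j_1<\cdots<j_r$.
\end{proof}

\begin{lemma}\label{BadPairs}
There is an absolute constant $c_0$ such that
$$|\UT_N|\ \PP\big(X_N=X'_N,\ \cG,\ \cG',\ \cB\big)\leq e^{c_0n^2}q^{-9\theta^2}.$$
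\end{lemma}

\begin{proof}
Fix a strip $S$, a balanced subspace $F'\subseteq\FF_q^S$, and an $s$-regular permutation $\sigma$. The space $F_S(Y)$ depends only on the coset $B^-Y$, and $F_S(Yg)=F_S(Y)g_S$ for $g\in B^-$. The $q^{\ell(\sigma)}$ cosets in $B^-\sigma B^-$ form a single $B^-$-orbit. By Lemma \ref{Transversal}, the proportion of them with $\dim(F_S(Y)\cap F')\geq10\theta$ is at most $2^wq^{-10\theta^2}$. Each coset contains at most one element of $\UT_K$. Apply Lemma \ref{Density} and sum over $\sigma$ to get
$$\PP\big(\text{$B$ is $s$-regular and }\dim(F_S(B)\cap F')\geq10\theta\big)\leq|K|!\,e^{|K|s}\,2^wq^{-10\theta^2}.$$
The same bound holds for $A^{-1}$. Condition on $A'$ and $B'$, and sum over the strips. The probability that $\cB$ holds and both walks satisfy (G1) is then at most
\begin{equation}\label{SeamBound}
2n\,|K|!\,e^{|K|s}\,2^wq^{-10\theta^2}.
\end{equation}

This event does not involve $M'$. Given $A,M,B,A',B'$, the equation $X_N=X'_N$ prescribes the value of $M'_N$. By Lemma \ref{Density} for $\UT_N$, the probability that $M'_N$ takes this value and satisfies (G4) is at most $e^{nt}q^{\theta^2}/|\UT_N|$. Multiply by (\ref{SeamBound}) to get the result.
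\end{proof}

\subsection{The second moment}

\begin{proof}[Proof of Theorem \ref{Cutoff}]
Since $\epsilon$ is arbitrary, it suffices to show that $d_{n,q}((2+2\epsilon)n^2)\to0$ uniformly in $q\geq q_0(\epsilon)$. Choose $q_0$ so that $\cG$ holds with high probability, and so that the bound in Lemma \ref{BadPairs} is at most $e^{-n^2}$. The latter is possible because $\theta\geq2\eta^2n/\epsilon$. All estimates below are uniform in $q\geq q_0$.

Let $L$ be the number of rings at the sites of $N$ up to time $t$. It is Poisson with mean $(n-1)t$. The values $m\leq(2+2\epsilon)n^2$ with $\PP(L=m)\geq n^{-3}$ carry probability $1-o(1)$, so one of them satisfies $\PP(\cG\mid L=m)=1-o(1)$. Fix such an $m$, and let
$$\nu(g)=\PP(X_N=g,\ \cG\mid L=m).$$
Then $\nu\leq\mu_m$, and $\nu$ has total mass $1-o(1)$. Furthermore,
$$\sum_g\nu(g)^2=\PP\big(X_N=X'_N,\ \cG,\ \cG'\mid L=L'=m\big).$$
Split this probability according to whether $\cB$ holds. Where it fails, condition on the two words, and apply Lemma \ref{GoodPairs} and Theorem \ref{Peeling} to the doubled word. Where it holds, apply Lemma \ref{BadPairs}. We obtain
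$$|\UT_N|\sum_g\nu(g)^2\leq\big(1+q^{-\epsilon n/4}\big)^n+n^6e^{-n^2}=1+o(1).$$
By the Cauchy--Schwarz inequality,
$$\bigg(\sum_g\Big|\nu(g)-\frac1{|\UT_N|}\Big|\bigg)^2\leq|\UT_N|\sum_g\nu(g)^2-2\sum_g\nu(g)+1=o(1).$$
Since $\sum_g|\mu_m(g)-\nu(g)|=o(1)$, we conclude that $d_{n,q}((2+2\epsilon)n^2)\leq d_{n,q}(m)=o(1)$, as desired.
\end{proof}

\begin{remark}
The size of the field is used twice. In Corollary \ref{Typical} it brings the two sides of (\ref{Sandwich}) close together, and after Lemma \ref{BadPairs} it absorbs the factor $e^{c_0n^2}$. A proof of cutoff for fixed $q$ along these lines would need replacements for both steps, but could use Section \ref{SectionPeeling} unchanged.
\end{remark}

\end{document}
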